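\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\oP}{\mathring{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
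\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Gaussian Multiplicative Chaos for Random Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Gaussian block band matrices in the delocalized phase, in every dimension. On mesoscopic energy windows, we prove that powers of the absolute characteristic polynomial converge to Gaussian multiplicative chaos in the whole subcritical range. In dimensions one and two the window may be as large as the Thouless energy, and on that scale the covariance of the limiting field is given by the spectral determinant of the Laplacian on the torus. In dimension one the result covers real and complex matrices of all band widths $N^{1/2+c}\le W\le N^{1-c}$. It follows from a Fisher--Hartwig formula, with explicit constants, for truncated fractional moments.
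\end{abstract}

\section{Introduction}

Fix a dimension $d\ge1$. For integers $W,L$, put $M=W^d$, $n=L^d$ and $N=Mn$, and divide $\{1,\dots,N\}$ into blocks of size $M$ labelled by the torus $\Z_L^d$. The random band matrix $H$ is the real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix whose entries are centered Gaussians, independent up to symmetry, with
\begin{equation}
\E|H_{ij}|^2=s_{ij}:=\frac{S_{ab}}{M}\quad(i\in a,\ j\in b),\qquad S_{ab}=\frac{\one\{|a-b|\le1\}}{2d+1}.
\end{equation}
For $\beta=2$ the off-diagonal entries are circularly symmetric.

Our subject is the characteristic polynomial of $H$ inside the spectrum. For mean-field matrices its logarithm is asymptotically a log-correlated Gaussian field \cite{FKS}, and the predictions of Fyodorov, Hiary and Keating \cite{FHK} suggest that its powers behave as Gaussian multiplicative chaos (GMC) measures. This was proved for the CUE in \cite{Webb,NSW} and for unitary invariant ensembles in \cite{BWW,CFLW}. Kivimae \cite{Kiv} reached the GOE and GSE, in a part of the $L^2$-range, by comparing their fractional moments with those of the GUE. Later results cover circular $\beta$-ensembles \cite{LN,CMNN} and non-Hermitian i.i.d.\ matrices \cite{CL}, and the leading order of the maximum is known for Wigner matrices \cite{BLZ}.

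None of these models has any spatial structure. Band matrices are the standard test of whether a random matrix prediction survives in a disordered medium. Delocalization and bulk universality have recently been proved for them \cite{YY,ER,D2,D3}. For their characteristic polynomials, the closest results we know concern the second mixed moment at microscopic distance in $d=1$, and use supersymmetry \cite{Sh1,Sh2,SS}. We show that the chaos is present throughout the subcritical phase, and that it carries the geometry of the torus.

Let $\rho_{sc}$ be the semicircle law on $[-2,2]$ and $m$ its Stieltjes transform. Fix $E\in(-2,2)$, and set
\[
\varrho=\Im m(E)=\tfrac12\sqrt{4-E^2},\qquad E_{\rm Th}=\frac{8\pi^2\varrho}{(2d+1)L^2}.
\]
The latter is the Thouless energy. We look at a window of size $\omega=\omega_N$ around $E$. \emph{Throughout, we assume that $d=1$ if $\beta=1$, and that for some constant $\fc>0$}
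\begin{equation}\label{assume}
L\ge N^{\fc},\qquad N^{-1+\fc}\le\omega\le\fc^{-1}L^{-\max(2,d)},\qquad E_{\rm Th}/\omega\to\theta\in(0,\infty].
\end{equation}
Such windows exist when $W\ge N^{1/2+c}$ in $d=1$, and when $W\ge N^{c}$ in $d\ge2$. With $U(z)=\int\log|\lambda-z|\rho_{sc}(d\lambda)$, define on the closed upper half-plane
\[
h(z)=\log|\det(H-z)|-NU(z),\qquad Y_N(w)=h(E+\omega w)-h(E+i\omega).
\]
The limit of $Y_N$ is the centered Gaussian field $Y$ on $\HH$ with covariance
\begin{equation}\label{cov}
\cC(w,w')=-\frac1\beta\sum_{q\in\Z^d}\log\left|\frac{k_q(w,w')k_q(i,i)}{k_q(w,i)k_q(i,w')}\right|,\qquad k_q(w,w')=\theta|q|^2-i(w-\overline{w'}).
\end{equation}
If $\theta=\infty$, only the term $k_0=-i(w-\overline{w'})$ is kept. If $\theta<\infty$ then $d\le2$, and the sum converges. Let
\begin{equation}\label{GMCdef}
\mu_\gamma(dx)=\lim_{\delta\to0}\delta^{\gamma^2/2\beta}e^{\gamma Y(x+i\delta)}dx
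\end{equation}
be the associated GMC measure on $\R$. For $\gamma>0$ it is nonzero exactly when $\gamma<\sqrt{2\beta}$. Finally, with $\mathsf G$ the Barnes function, put
\[
c_\beta(\gamma)=(2\pi)^{\gamma/2}\,\frac{\Gamma(\frac{1+\gamma}2)}{\sqrt\pi}\left(\frac{\mathsf G(3/2)}{\mathsf G(3/2+\gamma/\beta)}\right)^{\beta}.
\]

\begin{theorem}\label{GMCthm}
For every $\gamma\in(0,\sqrt{2\beta})$,
\[
\frac{e^{\gamma Y_N(x)}}{c_\beta(\gamma)(N\varrho\omega)^{\gamma^2/2\beta}}\,dx\ \Rightarrow\ \mu_\gamma(dx)
\]
in law, for the vague topology on $\R$. Moreover, for every compact interval $I$ of positive length, $\max_IY_N/\log(N\omega)\to\sqrt{2/\beta}$ in probability.
\end{theorem}

For $d=1$ and $\theta<\infty$, the product formula for $\sinh$ shows that on the real line, up to terms depending on $x$ or $y$ alone,
\[
\cC(x,y)=-\beta^{-1}\log(\cosh r-\cos r),\qquad r=\pi\sqrt{2|x-y|/\theta}.
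\]
So the field is log-correlated below the Thouless energy, and resembles a fractional Brownian motion of Hurst index $1/4$ above it. This is the crossover predicted by Altshuler and Shklovskii \cite{AS}, and the spectral determinant in \eqref{cov} appears in the physics work of Andreev and Altshuler \cite{AA}. Erd\H{o}s and Knowles \cite{EK} proved the Altshuler--Shklovskii formulas for smooth statistics on scales above $W^{-d/3}$.

As in \cite{BWW,Kiv}, the convergence is deduced from asymptotics of fractional moments.

\begin{theorem}\label{FHthm}
Fix $R>0$, $\varsigma\in(0,1)$, integers $0\le p\le p'$, and real $\gamma_1,\dots,\gamma_{p'}$ with $\gamma_1,\dots,\gamma_p>0$. Let $w_1,\dots,w_p\in\R$ and $w_{p+1},\dots,w_{p'}\in\HH$ satisfy $|w_j|\le R$, and $|w_j-\overline{w_l}|\ge(N\omega)^{-1+\varsigma}$ unless $j=l\le p$. Then for every sufficiently large constant $K$,
\[
\E\min\Big\{N^K,\ e^{\sum_j\gamma_jY_N(w_j)}\Big\}=(1+o(1))\exp\Big(\frac12\sum_{j,l=1}^{p'}\gamma_j\gamma_l\,\cC(w_j,w_l)\Big)\prod_{j=1}^pc_\beta(\gamma_j)(N\varrho\omega)^{\gamma_j^2/2\beta},
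\]
uniformly in the points. For real $x$, $\cC(x,x)$ stands for $\lim_{\delta\to0}[\cC(x+i\delta,x+i\delta)+\beta^{-1}\log\delta]$.
\end{theorem}

We comment on the scope of these results. The truncation at $N^K$ is there because the known local laws give no control of events of superpolynomially small probability. It plays no role in the statement of Theorem \ref{GMCthm}. The restriction to $d=1$ for real matrices comes from the estimates that we quote. In $d\ge3$ we reach windows of size $L^{-d}$, which fall short of the Thouless energy. We do not treat non-Gaussian entries or the critical exponent.

\subsection{Construction of GMC and sketch of the proof of Theorem \ref{GMCthm} from Theorem \ref{FHthm}}

Each term of \eqref{cov} is a positive semidefinite kernel. The term $q=0$ is the covariance of the harmonic extension of a standard log-correlated field, and the other terms add an independent field that is smooth up to $\R$. In particular,
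\begin{equation}\label{logcov}
\cC(w,w')+\beta^{-1}\log|w-\overline{w'}|\quad\text{is continuous on }\overline\HH\times\overline\HH.
\end{equation}
By the standard theory \cite{RV,Ber}, for $0<\gamma<\sqrt{2\beta}$ the limit \eqref{GMCdef} exists in probability and charges every open interval. At a fixed height $\delta>0$, Theorem \ref{FHthm} gives $Y_N(\cdot+i\delta)\Rightarrow Y(\cdot+i\delta)$. It remains to compare the heights $0$ and $\delta$. We do so in $L^2$, after removing the points that are too thick, following Berestycki \cite{Ber} and Lambert, Ostrovsky and Simm \cite{LOS}.

\subsection{Outline of the proof of Theorem \ref{FHthm}}

There is no usable formula for the eigenvalue density of $H$, so we argue dynamically, in three steps.

First, away from the real axis $h$ is nearly a martingale along the characteristic flow of \cite{SW,HL,YY}. Its bracket involves two resolvents at \emph{different} energies. We derive the required law, and a quantum unique ergodicity bound, from the known law at a single energy.

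Second, we give each determinant on the real axis its own small GOE or GUE component. As in \cite{XYYY,YY}, quantum unique ergodicity shows that this does not change the answer. Since the components are independent, the moment factorizes given $H$.

Third, each factor is computed by Dyson Brownian motion, using the observable of Bourgade \cite{Bou}. A Poincar\'e inequality along characteristics shows that the factor depends on $H$ through a single phase. This phase is equidistributed by the first step, a mechanism that goes back to \cite{BEYY}. The averaged factor is universal, so it can be read off from the determinant of the GOE or GUE.

\subsection{Structure of the paper}

Section \ref{prelim} reduces Theorem \ref{FHthm} to Propositions \ref{meso}, \ref{compare} and \ref{local}, one for each step above. Section \ref{GMCsec} proves Theorem \ref{GMCthm}. Section \ref{twores} contains the resolvent estimates. The three propositions are proved in Sections \ref{mesosec}, \ref{comparesec} and \ref{localsec}.

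\section{Preliminary Results}\label{prelim}

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec X'$ or $X=O_\prec(X')$ if $|X|\le N^\xi X'$ w.o.p.\ for every $\xi>0$. We write $a\sim b$ if $a=(1+o(1))b+O(N^{-D})$ for every $D$. All points may depend on $N$, which gives the uniformity of all statements.

Let $P_a$ be the projection on the block $a$. We write $\av X=N^{-1}\Tr X$, $\av X_a=M^{-1}\Tr P_aX$ and $|X|=(X^*X)^{1/2}$. The Schatten norms are $\|\cdot\|_k$, and $\|\cdot\|_{\max}$ is the largest modulus of an entry. With $G(z)=(H-z)^{-1}$, $G_j=G(z_j)$ and $m_j=m(z_j)$, define the $n\times n$ matrices
\[
\cP_{ab}(z_1,z_2)=\frac1M\Tr G_1P_aG_2P_b,\qquad\Theta(z_1,z_2)=\frac{m_1m_2}{1-m_1m_2S}.
\]
The only facts about band matrices that we import are the local law and quantum diffusion. They are proved in \cite{YY} for $d=1$, $\beta=2$, in \cite{ER} for $d=1$, $\beta=1,2$, in \cite{D2} for $d=2$, and in \cite{D3} for $d\ge3$.

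\begin{theorem}\label{input}
Let $\Phi=(N\Im z)^{-1}+W^{-1}(\Im z)^{-1/2}$ if $d=1$, and $\Phi=(N\Im z)^{-1}+W^{-d}$ if $d\ge2$. For fixed $\xi>0$, uniformly in $|\Re z|\le2-\xi$ and $N^{-1+\xi}\le\Im z\le1$,
\[
\|G-m\|_{\max}^2+\max_a|\av G_a-m|\prec\Phi,\qquad\|(\cP-\Theta)(z,\bar z)\|_{\max}\prec M\Phi^2.
\]
\end{theorem}

By \eqref{assume}, $\Phi\le C/(N\min(\Im z,\omega))$. Since $y\Im\av{G(x+iy)}$ increases with $y$ and $|\partial_z\av G|\le\Im\av G/\Im z$, it follows that
\begin{equation}\label{avlaw}
|\Tr G(z)-Nm(z)|\prec1/\min(\Im z,\omega)
\end{equation}
simultaneously for all $|\Re z|\le2-\xi$ and $0<\Im z\le1$. By the spectral theorem, for $0<y\le1/2$,
\begin{equation}\label{absG}
|G(x+iy)|\le C+C\int_y^{1/2}\Im G(x+iv)\,\frac{dv}v.
\end{equation}
Hence $|G|_{ii}\prec1$ on the domain of Theorem \ref{input}.

\subsection{Truncated moments}

Call a random variable $F=F_N$ \emph{tame} if it agrees w.o.p.\ with some $\tilde F$ such that $\E|\tilde F|^k\le N^{C_k}$ for all $k$, and then put $\E^*F=\E\tilde F$. By Cauchy--Schwarz, this is well defined up to $O(N^{-D})$ for every $D$. Products of tame variables are tame, as are maxima of polynomially many uniformly tame variables. For tame $F\ge0$ we have $\E\min(F,N^K)=\E^*F+O(N^{C_2-K})$.

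Conversely, suppose that $F\ge0$ and that $\E\min(F^k,N^K)\le N^{C_k}$ for all $k,K$ and $N\ge N_0(k,K)$. Then $F$ is tame: take $\tilde F=\min(F,N^{K_N})$ with $K_N\to\infty$ slowly.

\begin{lem}\label{interp}
Let $(\cL_s)_{s\in[0,1]}$ be real random variables such that
\[
\frac d{ds}\E\phi(\cL_s)=\E[a_s\phi'(\cL_s)+b_s\phi''(\cL_s)]\qquad\text{for all }\phi\in C_b^2.
\]
Suppose that $|a_s|+|b_s|$ is always at most $N^C$, and is w.o.p.\ at most $N^{-c}$, uniformly in $s$. If one of $e^{\cL_0},e^{\cL_1}$ is tame then so is the other, and $\E^*e^{\cL_0}\sim\E^*e^{\cL_1}$.
\end{lem}
\begin{proof}
The function $\phi(x)=(e^{-kx}+N^{-K})^{-1}$ satisfies $|\phi'|,|\phi''|\le k^2\phi$. So Gronwall's inequality gives $\E\phi(\cL_0)\sim\E\phi(\cL_1)$. Now $\phi$ is within a factor $2$ of $\min(e^{kx},N^K)$, and for $k=1$ we have $0\le e^x-\phi(x)\le N^{-K}e^{2x}$.
\end{proof}

\subsection{Reduction to three propositions}

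In the setting of Theorem \ref{FHthm}, put $w_0=i$, $\gamma_0=-\sum_{j\ge1}\gamma_j$ and $z_j=E+\omega w_j$. Thus $\sum_{j\ge1}\gamma_jY_N(w_j)=\sum_{j\ge0}\gamma_jh(z_j)$. We call the indices $1\le j\le p$ \emph{real}. After decreasing $\fc$, we have $|z_j-\bar z_l|\ge N^{-1+\fc}$ unless $j=l$ is real. We choose a small constant $\epsilon>0$, then a much smaller constant $\kappa>0$, and set
\[
t=N^{-1+\epsilon},\qquad\eta_*=N^{-1-\kappa}.
\]
For real $j$ let $\hat z_j=(z_j+tm(z_j))/\sqrt{1-t}$, so that $m(\hat z_j)=\sqrt{1-t}\,m(z_j)$. For other $j$ let $\hat z_j=z_j$. Write $\hat z_j=E+\omega\hat w_j$, and
\[
\hat\cL=\sum_{j\ge0}\gamma_jh(\hat z_j),\qquad\cH(z)=\Tr\log(H-z)-N\int\log(\lambda-z)\rho_{sc}(d\lambda).
\]

\begin{prop}\label{meso}
The variable $e^{\hat\cL}$ is tame, and $\E^*e^{\hat\cL}\sim\exp(\frac12\sum_{j,l\ge1}\gamma_j\gamma_l\cC(\hat w_j,\hat w_l))$. For $k\in\Z^p$ with $0<|k|\le N^{\epsilon/10}$,
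\[
\Big|\E^*\exp\Big(\hat\cL+2i\sum_{j=1}^pk_j\Im\cH(\hat z_j)\Big)\Big|\le N^{-\epsilon/4}\,\E^*e^{\hat\cL}.
\]
\end{prop}

Let $V,V_1,\dots,V_p$ be independent GOE ($\beta=1$) or GUE ($\beta=2$) matrices with off-diagonal variance $1/N$. Let $\cL_s$ be obtained from $\sum_{j\ge0}\gamma_jh(z_j)$ as follows: in the term of each real index $j$, replace $H$ by $\sqrt{1-s}\,H+\sqrt s\,V_j$ and $z_j$ by $z_j+i\eta_*$.

\begin{prop}\label{compare}
If $e^{\cL_t}$ is tame then so is $e^{\cL_0}$, and $\E^*e^{\cL_0}\sim\E^*e^{\cL_t}$.
\end{prop}

Fix a sequence $B=N^{o(1)}$, and let $x$ lie in a compact subset of $(-2,2)$. A deterministic $N\times N$ matrix $A$ of class $\beta$ with simple spectrum is \emph{regular at $x$} if
\[
\av{|A-x-it|^{-1}}\le B,\qquad\big|\av{(A-z)^{-1}}-m(x)\big|\le\frac B{N\Im z}\quad\text{for }z\in\HH,\ |z-x|\le N^{-1+\sqrt\epsilon}.
\]
With $\fm=m(x)$, define $\ell$ and $\vartheta\in[0,\pi)$ by
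\begin{align*}
\ell&=\log|\det(A+\sqrt tV-x-i\eta_*)|-\log|\det(A-x-t\fm)|-\tfrac12Nt\Re(\fm^2),\\
\vartheta&\equiv\Im\Tr\log(A-x-t\fm)+\tfrac\pi2+Nt\,\Re\fm\,\Im\fm\pmod\pi.
\end{align*}

\begin{prop}\label{local}
Fix $\gamma>0$. There are an absolute constant $C_0$ and a positive function $\Psi$ on $[0,\pi)$, depending on $N,x,\gamma$ but not on $A$, such that:
\begin{enumerate}
\item[(i)] $e^{\gamma\ell}$ is tame and $\E^*e^{\gamma\ell}\sim\Psi(\vartheta)$, uniformly in regular $A$;
\item[(ii)] $\Psi(\vartheta)\sim\Psi(\vartheta')$ whenever $|\vartheta-\vartheta'|\le N^{-C_0\kappa}$;
\item[(iii)] the mean $\bar\Psi$ of $\Psi$ satisfies $\bar\Psi\sim c_\beta(\gamma)\big(Nt(\Im\fm)^2\big)^{\gamma^2/2\beta}$.
\end{enumerate}
\end{prop}

The regularization $\eta_*$ is removed by a convexity argument.

\begin{lem}\label{dereg}
Let $u(\zeta)=\sum_{j\ge0}\gamma_jh(z_j+\zeta)$. If $e^{u(i\eta_*)}$ is tame then so is $e^{u(0)}$, and $\E^*e^{u(0)}\sim\E^*e^{u(i\eta_*)}$. The same holds for $u(\zeta)=\gamma h(\zeta)$, $\gamma>0$, when $H$ is replaced by $V$.
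\end{lem}
\begin{proof}
For $V$, the bound \eqref{avlaw} holds with $\omega=1$ by the local semicircle law \cite{EY}, and the proof is the same. Let $r=N^{-1-\kappa/2}$. For real $j$, the modulus $|\det(H-z_j-a-iy)|$ increases with $y$, and $U$ is Lipschitz. By \eqref{avlaw}, the other terms of $u$ vary by $o(1)$ on $|\zeta|\le2r$. Hence w.o.p.
\begin{equation}\label{mono}
u(a)\le u(a+i\eta_*)+o(1)\qquad\text{for all }a\in[-r,r].
\end{equation}
The diagonal entries of $H$ have variance at least $c/N$. So the density of $H-a$ with respect to $H$ has bounded moments and equals $1+O_\prec(Nr)$. Therefore a shift of $\zeta$ by $a\in[-r,r]$ preserves both the tameness of $e^{u(\zeta)}$ and, up to $\sim$, its expectation. By \eqref{mono} and a polynomial grid, $\sup_{|a|\le r}e^{u(a)}$ is tame. Also by \eqref{mono}, $\E^*e^{u(0)}$ is asymptotically at most $\E^*e^{u(i\eta_*)}$.

For the converse, apply the Poisson formula at $i\eta_*$ in the upper half-disc of radius $r$. At the point $re^{i\phi}$ of the arc, harmonic measure has density $O(\eta_*/r)$ in $\phi$, and $|u(re^{i\phi})-u(ir)|\prec1+|\log\sin\phi|$ by \eqref{avlaw}. Also $u(i\eta_*)-u(ir)\prec1$. Thus
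\[
u(i\eta_*)=\int u(a)\,\nu(da)+O_\prec(N^{-\kappa/2}),
\]
where $\nu$ is the normalized harmonic measure on $[-r,r]$. By Jensen's inequality, $e^{u(i\eta_*)}\le(1+o(1))\int e^{u(a)}\nu(da)$ w.o.p. Taking $\E^*$ and using the shift invariance completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FHthm}]
By \eqref{avlaw} and \eqref{absG}, for a suitable $B$ the matrix $A=\sqrt{1-t}\,H$ is w.o.p.\ regular at $z_1,\dots,z_p$. Let $\ell_j,\vartheta_j,\Psi_j$ be the corresponding quantities, with $V_j$ in place of $V$. The identity $U=\frac12\Re(m^2)-\log|m|$ gives
\[
\cL_t=\hat\cL+\sum_{j=1}^p\gamma_j\ell_j.
\]
Given $H$, the $\ell_j$ are independent. So $e^{\cL_t}$ is tame and $\E^*e^{\cL_t}\sim\E^*[e^{\hat\cL}\prod_j\Psi_j(\vartheta_j)]$.

Modulo $\pi$, the phase $\vartheta_j$ is $\Im\cH(\hat z_j)$ plus a constant. By Proposition \ref{meso} and the Erd\H{o}s--Tur\'an--Koksma inequality, the law of $(\vartheta_j)_{j\le p}$ under the weight $e^{\hat\cL}$ has discrepancy $O(N^{-\epsilon/10})$. If $\kappa$ is small, each cube with side of order $N^{-C_0\kappa}$ therefore receives asymptotically its uniform mass. By Proposition \ref{local}(ii),
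\begin{equation}\label{factor}
\E^*e^{\cL_t}\sim\E^*e^{\hat\cL}\prod_{j=1}^p\bar\Psi_j.
\end{equation}
For real $j$ we have $\hat w_j=w_j+(i+o(1))t\varrho/\omega$. By \eqref{logcov},
\[
\cC(\hat w_j,\hat w_j)=\cC(w_j,w_j)+\beta^{-1}\log\frac{\omega}{t\varrho}+o(1),
\]
while $\cC(\hat w_j,\hat w_l)=\cC(w_j,w_l)+o(1)$ for all other pairs. So $t$ cancels in \eqref{factor}, which becomes the right-hand side in the theorem. Finally, $\cL_0=u(i\eta_*)+o(1)$ w.o.p., and we conclude by Proposition \ref{compare} and Lemma \ref{dereg}.
\end{proof}

\begin{remark}\label{uniform}
The proof gives the formula of Theorem \ref{FHthm} for $\E^*$, also when the real $z_j$ are replaced by $z_j+i\eta_*$. Since $h(x)\le h(x+i\eta_*)+o(1)$, a polynomial grid shows that $\sup_{|x|\le R}e^{Y_N(x)}$ is tame. So is the supremum of $e^{|Y_N(w)|}$ over $|w|\le R$, $\Im w\ge(N\omega)^{-1+\varsigma}$. For all these variables, $\E^*$ may thus be taken to be the expectation on a single event of overwhelming probability.
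\end{remark}

\section{Proof of Theorem \ref{GMCthm}}\label{GMCsec}

Let $g=N\varrho\omega$, fix $f\in C_c(\R)$, and put
\[
e_0(x)=\frac{e^{\gamma Y_N(x)}}{c_\beta(\gamma)g^{\gamma^2/2\beta}},\qquad e_\delta(x)=\delta^{\gamma^2/2\beta}e^{\gamma Y_N(x+i\delta)}\quad(0<\delta\le1).
\]
Theorem \ref{FHthm} with $p=0$ gives convergence of the finite-dimensional laws of $Y_N$ on $\HH$, together with locally uniform second moment bounds. As $Y_N$ is harmonic, $Y_N\Rightarrow Y$ locally uniformly on $\HH$. In view of \eqref{GMCdef}, it suffices to show that
\begin{equation}\label{toshow}
\lim_{\delta\to0}\limsup_{N\to\infty}\E^*\Big|\int f\,(e_0-e_\delta)\,dx\Big|=0.
\end{equation}
Below, $x,y$ lie in the support of $f$, and $\delta,\delta'\in[0,1]$ are fixed. The bounds hold for large $N$, with constants independent of $\delta,\delta'$.

Since $\gamma^2<2\beta$, we can choose $\gamma'\in(\gamma,2\gamma)$ such that $a:=(\gamma^2-\frac12(2\gamma-\gamma')^2)/\beta<1$. For a small $\varsigma>0$, let $k_N=\lfloor(1-\varsigma)\log g\rfloor$ and
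\[
\cG_k(x)=\{Y_N(x+ie^{-k})\le\gamma'k/\beta\},\qquad\cG(x)=\bigcap_{k_0\le k\le k_N}\cG_k(x).
\]
Bound the indicator of $\cG_k(x)^c$ by $\exp[(\gamma'-\gamma)(Y_N(x+ie^{-k})-\gamma'k/\beta)]$. Theorem \ref{FHthm} and \eqref{logcov} then give, for $k\le k_N$ and $c=(\gamma'-\gamma)^2/2\beta$,
\begin{equation}\label{barrier}
\E^*[e_\delta(x);\cG_k(x)^c]\le Ce^{-ck},\qquad\E^*[e_\delta(x)e_{\delta'}(y);\cG_k(x)^c]\le C_{x,y}e^{-ck}\quad(x\ne y\text{ fixed}).
\end{equation}
By the first bound, inserting $\one_{\cG(x)}$ in \eqref{toshow} costs $O(e^{-ck_0})$. So it is enough to prove, for fixed $k_0\ge1$, that
\begin{equation}\label{second}
\lim_{\delta\to0}\limsup_{N\to\infty}\iint|f(x)f(y)|\,\Big|\E^*\big[(e_0-e_\delta)(x)(e_0-e_\delta)(y);\cG(x)\cap\cG(y)\big]\Big|\,dx\,dy=0.
\end{equation}

Bound the indicator of $\cG_k(x)$ by $\exp[(2\gamma-\gamma')(\gamma'k/\beta-Y_N(x+ie^{-k}))]$. If $|x-y|+\delta+\delta'\ge e^{-k_N}$, choose $k\in[k_0,k_N]$ with $e^{-k}$ comparable to this quantity. Theorem \ref{FHthm} gives
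\[
\E^*[e_\delta(x)e_{\delta'}(y);\cG(x)]\le C_{k_0}e^{ak}\le C'_{k_0}|x-y|^{-a}.
\]
In the remaining case $\delta=\delta'=0$ and $|x-y|<e^{-k_N}$. There we use $2e_0(x)e_0(y)\le e_0(x)^2+e_0(y)^2$, and the same bound with $k=k_N$ gives $\E^*[e_0(x)^2;\cG(x)]\le Cg^{\varsigma\gamma^2/\beta}e^{ak_N}$. This region contributes $O(g^{\varsigma\gamma^2/\beta-(1-a)(1-\varsigma)})$, which tends to zero if $\varsigma$ is small.

By dominated convergence we may now fix $x\ne y$. The second bound in \eqref{barrier} lets us drop the conditions with $k>k_1$ at a cost $C_{x,y}e^{-ck_1}$. By Theorem \ref{FHthm}, $\E^*[e_\delta(x)e_{\delta'}(y)]$ has a limit that is continuous in $(\delta,\delta')\in[0,1]^2$. Under the weight $e_\delta(x)e_{\delta'}(y)$, the finitely many remaining values of $Y_N$ converge to a Gaussian vector with covariance $\cC$ and mean $\gamma\cC(\cdot,x+i\delta)+\gamma\cC(\cdot,y+i\delta')$. This mean is also continuous on $[0,1]^2$. Hence the four terms in the expansion of \eqref{second} have the same limit as $N\to\infty$ and then $\delta\to0$, and they cancel. Letting $k_1\to\infty$ proves \eqref{second}.

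We turn to the maximum. By the convergence just proved, $\int_Ie^{\gamma Y_N}=g^{\gamma^2/2\beta+o(1)}$ in probability for every $\gamma\in(0,\sqrt{2\beta})$. The ratio of these integrals for $\gamma_1<\gamma_2$ gives $\max_IY_N\ge(\frac{\gamma_1+\gamma_2}{2\beta}-o(1))\log g$, and we let $\gamma_1\uparrow\sqrt{2\beta}$. In the other direction, $h(x)\le h(x+i\eta_*)+o(1)$, so by \eqref{avlaw} it suffices to consider $O(gN^{2\kappa})$ points at height $\eta_*$. By Remark \ref{uniform} with $\gamma=\sqrt{2\beta}$, the field exceeds $(1+\xi)\sqrt{2/\beta}\log g$ at any one of them with probability $O(g^{-1-2\xi})$. As $\kappa$ is arbitrarily small, a union bound completes the proof.\qed

\section{Asymptotics for Products of Two Resolvents}\label{twores}

In this section all spectral parameters lie in the domain of Theorem \ref{input} or its conjugate. We write $\eta=\min(\omega,|\Im z_1|,|\Im z_2|)$ and $\psi=(N\eta)^{-1/2}$. Then $\psi\ge cM^{-1/2}$ and $nM\psi^2=1/\eta$. Theorem \ref{input} and \eqref{absG} give
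\begin{equation}\label{block}
\|P_aGP_b\|_2+\|P_a|G|P_a\|_2\prec M\psi.
\end{equation}
Let $\|X\|_S^2=\sum s_{ij}|X_{ij}|^2=M^{-1}\sum S_{ab}\|P_aXP_b\|_2^2$. Since $\|P_aXGP_b\|_2^2\le\|P_aX|G|^{1/2}\|_2^2\,\|P_b|G|P_b\|$, we have, simultaneously for all $X$,
\begin{equation}\label{key}
\|XG\|_S^2\prec\psi\Tr X|G|X^*.
\end{equation}
The eigenvalues of $S$ are $\hat S_q=(2d+1)^{-1}(1+2\sum_{k=1}^d\cos(2\pi q_k/L))$, for $q\in\Z^d\cap(-L/2,L/2]^d$. Thus
\begin{equation}\label{gap}
1-|\hat S_q|\ge c|q|^2L^{-2},\qquad\sum_{q\ne0}(1-|\hat S_q|)^{-1}\prec1/\omega.
\end{equation}
For a deterministic $X$ we have $\E|\Tr HX|^2\le2\|X\|_S^2$ and
\begin{equation}\label{wick}
\E HXH=\sum_{a,b}S_{ab}\av X_bP_a+\cR[X],\qquad\cR[X]_{ij}=\one_{\beta=1}\one_{i\ne j}s_{ij}X_{ji}.
\end{equation}
Note that $|\Tr\cR[X]X'|\le\|X\|_S\|X'\|_S$.

We embed $H=H_0$ in the stationary process $dH_s=-\frac12H_s\,ds+d\mathcal B_s$, $s\le0$, where $\mathcal B$ is the matrix Brownian motion whose unit increments have the law of $H$. For $u\ge0$ put $z^u=e^{u/2}z+2\sinh(u/2)m(z)$. Then $m(z^u)=e^{-u/2}m(z)$, $\partial_uz^u=m(z^u)+z^u/2$, and $|\Im z^u|\asymp|\Im z|+u$ for small $u$. \emph{Along the flow}, $G$ means $(H_s-z^{-s})^{-1}$. By stationarity and continuity, estimates for $H$ hold at all times simultaneously. It\^o's formula gives
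\begin{equation}\label{dG}
dG=-G\,d\mathcal B\,G+(\tfrac12G+G\cE G)\,ds,\qquad\cE=\sum_{a,b}S_{ab}\av{G-m}_bP_a+\cR[G],\qquad\|\cE\|\prec\psi.
\end{equation}
Martingales are estimated by the Burkholder--Davis--Gundy inequality. The \emph{rate} of a martingale is the time derivative of its quadratic variation.

\begin{lem}\label{same}
If $z_1,z_2\in\HH$, then $\|\cP-\Theta\|_{\max}\prec M\psi^3$ and $\|\Theta\|_{\infty\to\infty}\le C$.
\end{lem}
\begin{proof}
Here $|m_1m_2|\le1$ and $\Re(m_1m_2)\le1-c$. Since the diagonal of $S$ is a positive constant, $1-m_1m_2S$ is strictly diagonally dominant, so its inverse is bounded on $\ell^\infty$.

Let $X=M^{-1}G_1P_aG_2P_b$, so that $\Tr HX=\delta_{ab}\av{G_2}_a+z_1\cP_{ab}$. Write $\Tr HX=\sum_\alpha g_\alpha v_\alpha$, where the $g_\alpha$ are the standard Gaussians making up the rows of $H$ in block $b$, and $v_\alpha=\Tr(\partial_\alpha H)X$. Meyer's inequality \cite[Proposition 1.5.4]{Nua}, in these variables only, states that for every $k\ge2$
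\[
\Big\|\sum_\alpha(g_\alpha v_\alpha-\partial_\alpha v_\alpha)\Big\|_{L^k}\le C_k\Big\|\Big(\sum_\alpha|v_\alpha|^2+\sum_{\alpha,\alpha'}|\partial_{\alpha'}v_\alpha|^2\Big)^{1/2}\Big\|_{L^k}.
\]
Only boundedly many blocks occur in the two sums on the right. By \eqref{block} they are $O_\prec(M^{-3}(M\psi)^4)$ and $O_\prec(M^{-4}(M\psi)^6)$, so the right side is $O_\prec(M\psi^3)$. By \eqref{wick} and \eqref{block},
\[
\sum_\alpha\partial_\alpha v_\alpha=-\cP_{ab}\sum_cS_{bc}\av{G_1}_c-(\cP S)_{ab}\av{G_2}_b+O_\prec(M\psi^3),
\]
where the error comes from $\cR$. Using Theorem \ref{input} and $z_1+m_1=-1/m_1$, we obtain $\cP=m_1m_2(1+\cP S)+O_\prec(M\psi^3)$ entrywise. The claim follows.
\end{proof}

\begin{lem}\label{opp}
There is $\epsilon_1>0$ such that the following holds for each fixed $R$. Let $z_1,z_2\in\HH$ satisfy
\begin{equation}\label{close}
|z_j-E|\le(2-|E|)/10,\qquad|z_1-z_2|\le R\omega+\tfrac12\min_j\Im z_j.
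\end{equation}
If $\eta\ge N^{-\epsilon_1}\omega$, then $n\|(\cP-\Theta)(z_1,\bar z_2)\|_{\max}\prec N^{-\epsilon_1}/\omega$.
\end{lem}
\begin{proof}
Suppose first that $\min_j\Im z_j\ge2(R+1)\omega$. With $z=(z_1+z_2)/2$ and $v=(z_1-z_2)/(2i)$, consider
\[
F(\zeta)=n\omega\,(\cP-\Theta)_{ab}(z+\zeta v,\bar z+\zeta\bar v),\qquad|\zeta|\le2.
\]
Both arguments stay at distance at least $\omega$ from $\R$. So $F$ is holomorphic, and $F\prec1$ by \eqref{block} and \eqref{gap}. For real $\zeta$ the arguments are conjugate, and Theorem \ref{input} gives $F\prec(N\omega)^{-1}$. In the upper half-disc, the diameter has harmonic measure larger than $1/3$ as seen from $i$. The two-constants theorem yields $F(i)\prec(N\omega)^{-1/3}$, and at $\zeta=i$ the arguments are $(z_1,\bar z_2)$.

Otherwise $|z_1-z_2|=O(\omega)$, and for some $u=O(\omega)$ the first case applies to $(z_1^u,z_2^u)$, with a larger $R$. Along the flow on $[-u,0]$, \eqref{dG} gives
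\begin{equation}\label{dP}
d\cP=(\cP+\cP S\cP)\,ds+\text{errors},\qquad d\Theta=(\Theta+\Theta S\Theta)\,ds.
\end{equation}
Up to exchanging the two resolvents, the entry $ab$ has three kinds of errors. We bound them by \eqref{block}, \eqref{key} and $\|G_1P_a\|_4^2\le\eta^{-1}\|P_a|G_1|P_a\|_2\prec M\psi/\eta$. The drift coming from $\cE$ is at most
\[
M^{-1}\|\cE\|\,\|G_1P_a\|_4\|P_aG_2P_b\|_2\|P_bG_1\|_4\prec M\psi^3/\eta.
\]
The contribution of $\cR$ to the It\^o cross term is at most $M^{-1}\|G_1P_aG_2\|_S\|G_2P_bG_1\|_S\prec M\psi^3/\eta$. The martingale has rate at most
\[
CM^{-2}\|G_1P_aG_2P_bG_1\|_S^2\prec M^2\psi^5/\eta.
\]
After integration in time, the errors are $O_\prec(N^{C\epsilon_1}(N\omega)^{-1/4}/(n\omega))$.

The difference $\Delta=\cP-\Theta$ has the linear drift $\Delta+\Theta S\Delta+\Delta S\cP$. By the Neumann series and the Ward identity, the absolute row and column sums of $\Theta$ and $\cP$ are w.o.p.\ at most $C/\min_j\Im z_j^{-s}$. So Gronwall's inequality costs a factor $O(N^{C\epsilon_1})$, and $n\omega\|\Delta\|_{\max}\prec N^{C\epsilon_1}(N\omega)^{-1/4}$ at time $0$. This is at most $N^{-\epsilon_1}$ if $\epsilon_1$ is small.
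\end{proof}

Below the scale $\omega$ we need a form of quantum unique ergodicity. Let $\oP_a=P_a-1/n$, let $\Pi$ be the projection on the vectors of $\mathbb C^n$ with zero sum, and put $\cP^\circ=\Pi\cP\Pi$. Define
\[
\cZ[X]=\big(M^{-1/2}\Tr X\oP_a\big)_a\in\mathbb C^n,\qquad\cX(z_1,z_2)=\frac1M\sum_a\Tr|G_1|\oP_a|G_2|\oP_a.
\]
If $(\lambda_k,\mathbf u_k)$ are the eigenpairs of $H$ and $v_{kl}=\cZ[\mathbf u_l\mathbf u_k^*]$, then
\begin{equation}\label{spectral}
\cP^\circ=\sum_{k,l}\frac{v_{kl}v_{kl}^*}{(\lambda_k-z_1)(\lambda_l-z_2)},\qquad\cX=\sum_{k,l}\frac{|v_{kl}|^2}{|\lambda_k-z_1||\lambda_l-z_2|}\ge\|\cP^\circ\|_1.
\end{equation}
The next proof uses the self-improving structure of traceless observables found in \cite{CES}. See \cite{ER} for related bounds in $d=1$.

\begin{lem}\label{QUE}
Fix $R,\xi>0$. If $|\Re z_j-E|\le R\omega$ and $N^{-1+\xi}\le|\Im z_j|\le1$, then $\cX(z_1,z_2)+|\cZ[G_1]|^2\prec1/\omega$.
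\end{lem}
\begin{proof}
Let $\eta_0=N^{-\epsilon_2}\omega$ and $\Lambda=(\eta_0\omega)^{-1/2}$, where $\epsilon_2>0$ is arbitrarily small. It suffices to prove the bound $\Lambda$. We use induction on the lower bound for $|\Im z_j|$, for all $R$ at once.

Insert \eqref{absG} in $\cX$. The constant terms contribute $O_\prec(n)$, and $n\le C/\omega$. So a bound on $\cX$ follows from the same bound, at all larger heights up to $1/2$, on
\begin{equation}\label{imim}
M^{-1}\sum_a\Tr(\Im G_1)\oP_a(\Im G_2)\oP_a.
\end{equation}
This is a linear combination of four values of $\Tr\cP^\circ$. Heights above $1/2$ follow by monotonicity.

\emph{Heights at least $\eta_0$.} Theorem \ref{input} gives $|\cZ[G]|^2\prec(N\eta_0^2)^{-1}\le\Lambda$. If both heights are at most $\omega$, then $\Tr\cP^\circ\prec1/\omega$ by Lemmas \ref{same} and \ref{opp} and \eqref{gap}. Otherwise, replacing $\oP_a$ by $P_a$ increases \eqref{imim}, and the result is $O_\prec(\Lambda)$ by \eqref{block}.

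\emph{Induction step.} Suppose the claim holds above a height $\eta'\le\eta_0$. Let $\eta=N^{-\delta}\eta'$ and $\psi=(N\eta)^{-1/2}$, where $\delta$ is much smaller than $\xi$ and $\epsilon_2$. By \eqref{spectral}, $\cX\prec N^{2\delta}\Lambda$ at heights above $\eta/2$. We run the flow for a time $C\eta'$, so that the claim holds at the start. By \eqref{key},
\begin{equation}\label{key2}
M^{-1}\sum_a\|G_1\oP_aG_2\|_S^2\prec\psi\cX/\eta.
\end{equation}

Consider first $\cZ=\cZ[G]$. Its martingale part has total rate $O_\prec(\psi\cX/\eta)$. In its drift $\frac12\cZ+\cZ[G\cE G]$, write
\[
\cE=\av{G-m}+M^{-1/2}\sum_a(S\cZ)_a\oP_a+\cR[G].
\]
The first term contributes $O_\prec(\psi^2|\cZ[G^2]|)$, and $|\cZ[G^2]|\le\sum_k|v_{kk}||\lambda_k-z|^{-2}\prec(\cX N/\eta)^{1/2}$. The second contributes at most $\|\cP^\circ\||\cZ|\le\cX|\cZ|$. The third contributes $O_\prec((\psi\cX)^{1/2}/\eta)$, by \eqref{key2} and $\|G\|_S^2\prec1/\eta$. Since $\eta'\cX\prec N^{2\delta-\epsilon_2/2}$, Gronwall's inequality gives $|\cZ|^2\prec\Lambda(1+N^{C\delta}\psi)\prec\Lambda$ at heights above $\eta/2$. The resolvent identity and Cauchy's estimate then give $|\cZ[G_1G_2]|^2\prec\Lambda/\eta^2$ at heights between $\eta$ and $3/4$.

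Next consider $\Tr\cP^\circ$. The quadratic term of \eqref{dP} contributes
\[
|\Tr\Pi\cP S\cP|\le|\Tr\cP^\circ S\cP^\circ|+N^{-1}|\cZ[G_1G_2]|^2\prec\cX^2+\psi^2\Lambda/\eta.
\]
Put $F=M^{-1}\sum_a\oP_aG_2\oP_a$, so that $\Tr\cP^\circ=\Tr G_1F$ and $\big\||G_1|^{1/2}F|G_1|^{1/2}\big\|_1\le\cX$. The drift $\Tr G_1\cE G_1F$ is then $O_\prec(\psi\cX/\eta)$. So is the contribution of $\cR$ to the cross term, by \eqref{key2}. By \eqref{key}, the martingale has rate at most $C\|G_1FG_1\|_S^2\prec\psi\cX^2/\eta$. The terms with $G_1$ and $G_2$ exchanged are identical. Altogether,
\[
|\Tr\cP^\circ|\prec\Lambda+N^{C\delta}(\eta_0\Lambda+\psi^{1/2})\Lambda\prec\Lambda.
\]
This completes the step, and boundedly many steps reach $N^{-1+\xi}$.
\end{proof}

\begin{corr}\label{trace}
Let $z_1,z_2\in\HH$ satisfy \eqref{close} and $|\Re z_j-E|\le R(\omega+\Im z_j)$. Then both at $(z_1,z_2)$ and at $(z_1,\bar z_2)$,
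\[
|\Tr S(\cP-\Theta)|\prec(\psi+N^{-\epsilon_1})/\eta.
\]
\end{corr}
\begin{proof}
By Lemmas \ref{same} and \ref{opp}, only $(z_1,\bar z_2)$ with $\eta<N^{-\epsilon_1}\omega$ remains. There $\Tr S\cP=\av{G_1G_2^*}+\Tr S\cP^\circ$, and the last term is $O_\prec(1/\omega)$ by Lemma \ref{QUE}. By \eqref{gap}, $\Tr S\Theta=(m_1-\bar m_2)/(z_1-\bar z_2)+O_\prec(1/\omega)$. Conclude by the resolvent identity and \eqref{avlaw}.
\end{proof}

\section{Proof of Proposition \ref{meso}}\label{mesosec}

Along the flow, It\^o's formula and \eqref{wick} give
\[
d\cH=\Tr(G\,d\mathcal B)-\tfrac12\cQ\,ds,\qquad\cQ=M\sum_{a,b}S_{ab}\av{G-m}_a\av{G-m}_b+\Tr\cR[G]G.
\]
Here the deterministic drift $\frac N2(m^2-1)$ of $\Tr\log(H-z)$ has cancelled against the centering. The bracket of two such martingales has time derivative
\[
\tfrac2\beta\Tr S\cP-\one_{\beta=1}\sum_is_{ii}(G_1)_{ii}(G_2)_{ii}=:\tfrac2\beta\Tr S\Theta+\cQ'.
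\]
If $\beta=1$, then $d=1$ and $n\le CN^{-\fc}/\omega$, and $\Tr\cR[G]G=\Tr S\cP(z,z)+O_\prec(n)$. So Lemma \ref{same} and Corollary \ref{trace} give
\begin{equation}\label{errors}
|\cQ|+|\cQ'|\prec(\psi+N^{-c})/\eta,
\end{equation}
with $c>0$ independent of $\epsilon$.

Fix a small constant $u_0$, and run the flow on $[-u_0,0]$ with the endpoints $\hat z_j$. Let $\cM_j$ be the martingale attached to $\hat z_j$, and put $\cM=\sum_{j\ge0}\gamma_j\Re\cM_j$. All heights at time $-u$ are at least $c(t+u)$, so the integral of \eqref{errors} over $u\le C\omega$ is $O_\prec(N^{-\epsilon/2})$. For larger $u$, the points $\hat z_j^u$ are within $O(\omega)$ of one another and $\sum_j\gamma_j=0$. As $\cQ$ and $\cQ'$ are holomorphic, Cauchy's estimate gains a factor $\omega/u$ in the weighted sums, and the same bound results.

It remains to bound the value at time $-u_0$. At points with $\Im z\asymp1$, Gaussian concentration gives $\Tr G-\E\Tr G\prec\sqrt n$, since $\|G^2\|_S^2\le Cn$. Taking expectations in the equation for $\cH$ and using stationarity, we get $|m+z/2|\,|\E\Tr G-Nm|=\frac12|\E\cQ|$. So $\partial_z\cH=Nm-\Tr G\prec N^{-c}/\omega$ there. Using $\sum_j\gamma_j=0$ again, the initial value is $O_\prec(N^{-c})$. We conclude that
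\begin{equation}\label{mart}
\hat\cL=\cM+O_\prec(N^{-\epsilon/2}).
\end{equation}

With $\zeta=m_1m_2$, we have
\[
\int_0^{u_0}\Tr S\Theta(z_1^u,z_2^u)\,du=\Tr\log(1-e^{-u_0}\zeta S)-\Tr\log(1-\zeta S).
\]
The mixed derivative $\partial_{z_1}\partial_{z_2}$ of the first term is $O(n)$. So is that of the second when $z_1,z_2$ lie in the same half-plane. After summation against $\gamma_j\gamma_l$, these terms contribute $O(n\omega^2)=O(\omega)$. The bracket of $\cM$ is therefore $[\cM]=\sigma^2+O_\prec(N^{-\epsilon/2})$, where
\[
\sigma^2=-\frac1\beta\sum_q\sum_{j,l\ge0}\gamma_j\gamma_l\log\big|1-m(\hat z_j)\overline{m(\hat z_l)}\,\hat S_q\big|.
\]
For $q=0$, and for every fixed $q$ if $\theta<\infty$,
\[
1-m(\hat z_j)\overline{m(\hat z_l)}\,\hat S_q=(1+o(1))\frac\omega{2\varrho}k_q(\hat w_j,\hat w_l).
\]
This follows from $1-m_1m_2=m_1m_2(z_1-z_2)/(m_1-m_2)$ and the formula for $\hat S_q$. By \eqref{gap}, the inner sum for $q\ne0$ is $O(\omega^2L^4|q|^{-4})$. If $\theta<\infty$, this bound is summable. If $\theta=\infty$, its sum tends to zero by \eqref{assume}. Hence $\sigma^2=\sum_{j,l\ge1}\gamma_j\gamma_l\cC(\hat w_j,\hat w_l)+o(1)$, and in particular $\sigma^2=O(\log N)$.

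Now let $|k|\le N^{\epsilon/10}$, allowing $k=0$, and put $u_1=N^\epsilon t$. Let $\cN$ be the increment of $2\sum_{j=1}^pk_j\Im\cM_j$ from time $-u_1$. Then
\[
2\sum_jk_j\Im\cH(\hat z_j)=\chi+\cN+O_\prec(|k|N^{-\epsilon/2}),
\]
where $\chi$ is determined at time $-u_1$. For real $j$ and $u\le u_1$, \eqref{gap} gives $\Tr S\Theta(\hat z_j^u,\overline{\hat z_j^u})=(t+u)^{-1}+O_\prec(1/\omega)$. By the separation of the points, all other values of $\Tr S\Theta$ that occur are $O_\prec(N^{1-\fc})$. Therefore
\[
[\cN]=\tau^2+O_\prec(|k|^2N^{-\epsilon/2}),\qquad[\cM,\cN]\prec|k|N^{-\epsilon/2},\qquad\tau^2:=\tfrac4\beta|k|^2\log(1+N^\epsilon).
\]

Stop both martingales when $[\cM]$ reaches $\sigma^2+1$ or $[\cN]$ reaches $\tau^2+1$. With overwhelming probability this does not happen. Let $Z$ be the exponential martingale of $\cM+i\cN$. Then $e^{(\sigma^2-\tau^2)/2}Z_0$ has polynomially bounded moments, and by \eqref{mart}
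\[
\exp\Big(\hat\cL+2i\sum_jk_j\Im\cH(\hat z_j)\Big)=e^{(\sigma^2-\tau^2)/2}e^{i\chi}Z_0\,\big(1+O_\prec(N^{-3\epsilon/10})\big).
\]
Since $Z_{-u_1}$ is positive with mean one, $|\E e^{i\chi}Z_0|=|\E e^{i\chi}Z_{-u_1}|\le1$. The case $k=0$, in which $\chi=\tau=0$ and $\E Z_0=1$, gives the first claim. For $k\ne0$ we have $e^{-\tau^2/2}\le N^{-\epsilon}$, which gives the second.\qed

\section{Proof of Proposition \ref{compare}}\label{comparesec}

We begin with a rough bound for small Gaussian perturbations, which is used again in Section \ref{localsec}. From now on, the constants $C$ in the exponents $C\epsilon$ and $C\kappa$ are absolute.

\begin{lem}\label{rough}
Let $A=\mathrm{diag}(a_1,\dots,a_N)$. Let $X$ be a matrix of class $\beta$ with independent centered Gaussian entries of variance at most $2t/N$. Suppose that $\Im\tilde z\asymp t$, $|z-\tilde z|=O(t)$ and $\Im z\ge\eta_*$. Put $D=(A-\tilde z)^{-1}$ and $\varphi_k=|D_{kk}|$, and assume $\sum_k\varphi_k\prec N$. Then $R=(A+X-z)^{-1}$ satisfies
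\[
|R_{kl}-D_{kl}|\prec N^{-1+C\epsilon}\varphi_k\varphi_l.
\]
In particular, $R=|D|^{1/2}K|D|^{1/2}$ with $\|K\|\prec N^{C\epsilon}$.
\end{lem}
\begin{proof}
Let $x_k$ be the columns of $X$, and denote the resolvents of minors by superscripts. Schur's formulas read
\[
R_{kk}^{-1}=a_k-z+X_{kk}-x_k^*R^{(k)}x_k,\qquad R_{kl}=-R_{kk}R^{(k)}_{ll}\big(X_{kl}-x_k^*R^{(kl)}x_l\big)\quad(k\ne l).
\]
The entries of $X$, and the coordinates of $x_k$ in the eigenbasis of a minor not containing $k$, are $O_\prec(\sqrt{t/N})$. By interlacing, the two quadratic forms are thus $O_\prec(\frac tN(\Tr|R|+1/\Im z))$, simultaneously for all spectral parameters.

Take first the parameter $\Re\tilde z+iy$ with $y\ge N^\epsilon t$. If $\Tr|R|\le N^{1+\epsilon/2}$, the random terms in $R_{kk}^{-1}$ are $o(y)$. Then $\Im R_{kk}\le Cy\varphi_k^2$, and
\[
\Tr|R|\le\sum_k(\Im R_{kk}/y)^{1/2}\le C\sum_k\varphi_k\prec N.
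\]
By continuity from $y=1$, this holds at $y=N^\epsilon t$. Hence $\Tr|R|\prec N^{1+3\epsilon}$ at the given $z$. So $R_{kk}^{-1}-D_{kk}^{-1}\prec N^{-1+4\epsilon}$, and the trivial bound $|R_{kk}|\le1/\eta_*$ improves to $|R_{kk}|\prec N^{5\epsilon}\varphi_k$. The same holds for $R_{ll}^{(k)}$. Inserting these bounds in Schur's formulas proves the first claim. The second follows by estimating the error in Hilbert--Schmidt norm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
The matrices in the terms of $\cL_s$ are jointly Gaussian. Let $\Sigma_H$ and $\Sigma_V$ be the covariances of $H$ and $V$. The derivative in $s$ of the covariance between the $j$-th and $l$-th matrices is $\Sigma_V-\Sigma_H$ if $j=l$ is real. It vanishes if neither index is real, and it is a bounded multiple of $\Sigma_H$ otherwise.

Let $R_j$ be the resolvent in the $j$-th term, and let $R_l'\in\{R_l,R_l^*\}$. We have
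\begin{align*}
M\sum_{a,b}S_{ab}\av{R_j}_a\av{R_j}_b&=N\av{R_j}^2+\cZ[R_j]^TS\cZ[R_j],\\
\frac1M\sum_{a,b}S_{ab}\Tr R_jP_aR_l'P_b&=\av{R_jR_l'}+\frac1M\sum_{a,b}S_{ab}\Tr R_j\oP_aR_l'\oP_b.
\end{align*}
The first terms on the right are exactly those produced by $\Sigma_V$. So Gaussian interpolation gives an identity of the form in Lemma \ref{interp}, in which $|a_s|+|b_s|$ is bounded by a constant times the maximum, over real $j$ and all $l$, of
\begin{equation}\label{four}
|\cZ[R_j]|^2,\qquad\frac1M\sum_{a,b}S_{ab}|\Tr R_j\oP_aR_l'\oP_b|,\qquad n\max_i|(R_l)_{ii}|^2,\qquad\one_{j\ne l}|\av{R_jR_l'}|.
\end{equation}
The third quantity accounts for the diagonal entries when $\beta=1$.

Condition on $H$ and pass to its eigenbasis. Apply Lemma \ref{rough} with $A=\sqrt{1-s}\,H$ and $\tilde z=\sqrt{1-s}\,\hat z_j$. Writing $G_l=G(\hat z_l)$, we get $R_l=|G_l|^{1/2}K_l|G_l|^{1/2}$ with $\|K_l\|\prec N^{C\epsilon}$; this is trivial if $l$ is not real. By Cauchy--Schwarz, the second quantity in \eqref{four} is $O_\prec(N^{C\epsilon}\cX(\hat z_j,\hat z_l))$. The third is $O_\prec(N^{C\epsilon}n)$. For the fourth,
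\[
|\av{R_jR_l'}|\prec N^{C\epsilon}\av{|G_j||G_l|}\le N^{C\epsilon}\frac{\av{|G_j|}+\av{|G_l|}}{|\hat z_j-\overline{\hat z_l}|}\prec N^{1-\fc+C\epsilon}.
\]
For the first, Lemma \ref{rough} and \eqref{spectral} give
\[
|\cZ[R_j]|\prec|\cZ[G_j]|+N^{-1+C\epsilon}\sum_{k,k'}\varphi_k\varphi_{k'}|v_{kk'}|\prec|\cZ[G_j]|+N^{C\epsilon}\cX(\hat z_j,\hat z_j)^{1/2}.
\]
By Lemma \ref{QUE}, all four quantities are $O_\prec(N^{1-\fc+C\epsilon})$. The time interval has length $N^{-1+\epsilon}$, so Lemma \ref{interp} applies after rescaling time.
\end{proof}

\section{Proof of Proposition \ref{local}}\label{localsec}

Write $\varrho_x=\Im\fm$, $\tilde z=x+t\fm$, and
\[
T=Nt\varrho_x^2\asymp N^\epsilon,\qquad y_*=N\varrho_x\eta_*\asymp N^{-\kappa},\qquad J=\lceil N^{\sqrt\epsilon/2}\rceil.
\]
A \emph{configuration} is a deterministic increasing sequence $\alpha=(\alpha_k)_{|k|\le J}$ with $\max_k|\alpha_k-\pi k|\prec1$. We identify it with a diagonal matrix. Comparison with an integral gives, uniformly in $y>0$,
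\begin{equation}\label{lattice}
g_\alpha(iy):=\sum_k\frac1{\alpha_k-iy}=\frac{2i}\pi\arctan\frac{\pi J}y+O_\prec(1/y).
\end{equation}
Let $X$ be a GOE or GUE matrix of size $2J+1$ with off-diagonal variance $T$, and define
\[
\ell(\alpha)=\log|\det(\alpha+X-iy_*)|-\log|\det(\alpha-iT)|+\frac T2,\qquad\phi(\alpha)=\sum_k\arctan\frac{\alpha_k}T.
\]
We first study this finite model, and then reduce the proposition to it.

\begin{lem}\label{moments}
For every even $k\ge2$ we have $\E e^{k\ell(\alpha)}\le N^{C_k}$.
\end{lem}
\begin{proof}
We use the duality of \cite{Des}. For $y\in\R^k$,
\[
\E\prod_{j=1}^k\det(\alpha+X-iy_j)=\E\prod_{j=1}^k\det(\alpha-i\mathsf y_j).
\]
Here $\mathsf y$ is the spectrum of $\mathrm{diag}(y)+X'$, and $X'$ is a $k\times k$ GUE ($\beta=2$) or GSE ($\beta=1$) matrix whose spectrum $v$ has density proportional to $\prod_{j<l}|v_j-v_l|^{4/\beta}e^{-|v|^2/2T}$. (The generators of the two eigenvalue processes agree on the polynomial $\prod_{j,l}(\alpha_l-iy_j)$.)

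Take half of the $y_j$ equal to $y_*$ and half equal to $-y_*$. By Weyl's inequality, $|\mathsf y_j|\le|v_j|+1$. The derivative of $\log|\det(\alpha-iy)|$ in $y>0$ is $\Im g_\alpha(iy)>0$. So by \eqref{lattice},
\[
\log\frac{|\det(\alpha-i\mathsf y_j)|}{|\det(\alpha-iT)|}+\frac T2-\frac{v_j^2}{2T}\le1-\frac{(|v_j|-T)^2}{2T}+N^{o(1)}\Big|\log\frac{|v_j|+1}T\Big|\le C-\frac{(|v_j|-T)^2}{4T}.
\]
Integrating over $v$ proves the claim.
\end{proof}

\begin{lem}\label{relax}
For any two configurations $\alpha,\alpha'$ there is a coupling in which
\[
|\ell(\alpha)-\ell(\alpha')|\prec N^{C\kappa}\big(|\phi(\alpha)-\phi(\alpha')|+T^{-1/4}\big).
\]
\end{lem}
\begin{proof}
For $\nu\in[0,1]$, run Dyson Brownian motion
\[
d\lambda_k=\sqrt{2/\beta}\,dB_k+\sum_{l\ne k}\frac{ds}{\lambda_k-\lambda_l},\qquad\lambda(0)=\alpha^\nu:=(1-\nu)\alpha+\nu\alpha',
\]
with the same noise for all $\nu$. Then $\lambda(T)$ has the law of the spectrum of $\alpha^\nu+X$. By the maximum principle, the solution is Lipschitz in $\nu$. Almost surely there are no collisions for almost every $\nu$, and then $u=\partial_\nu\lambda$ solves
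\[
\dot u_k=(\mathcal Ku)_k:=\sum_{l\ne k}\frac{u_l-u_k}{(\lambda_k-\lambda_l)^2},\qquad\|u\|_\infty\le\|\alpha-\alpha'\|_\infty\prec1.
\]
Since $\partial_\nu\ell(\alpha^\nu)$ is deterministically $O(N^C)$, it suffices to bound it for each fixed $\nu$.

Let $\eta_s>0$ satisfy $\dot\eta_s=-1$. Put
\[
G_k=(\lambda_k-i\eta_s)^{-1},\quad p_k=\Im G_k=\eta|G_k|^2,\quad f[v]=\sum_kv_kG_k,\quad g=f[1],\quad P=\Im g.
\]
If $\dot v=\mathcal Kv-r$, then It\^o's formula and $G_l-G_k=(\lambda_k-\lambda_l)G_kG_l$ give, as in \cite{Bou},
\begin{equation}\label{obs}
\begin{split}
df[v]&=\sum_kv_k\,d\Xi_k-\sum_kr_kG_k\,ds,\\
d\Xi_k&=\big((g-i)G_k^2+(\tfrac2\beta-1)G_k^3\big)ds-\sqrt{2/\beta}\,G_k^2\,dB_k.
\end{split}
\end{equation}
Writing $\|v\|_p=\sum_kp_k|v_k|$, we see that
\begin{equation}\label{size}
\sum_kv_k\,d\Xi_k\ \text{ has drift at most }\ \Big(|g-i|+\frac1\eta\Big)\frac{\|v\|_p}\eta\ \text{ and rate at most }\ \frac{2\|v\|_p^2}{\eta^2}.
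\end{equation}
In the first three steps we take $\eta_s=N^\kappa+T-s$, for $0\le s\le T$.

\emph{Step 1: the local law.} At time zero $g-i\prec1/\eta_0$, by \eqref{lattice}. Stop when $\eta|g-i|$ reaches $N^{\kappa/2}$. Until then, the coefficient of $g-i$ in \eqref{obs} with $v=1$ is at most $P/\eta$ in modulus, and $\exp\int_{s'}^sP/\eta\le2\eta_{s'}/\eta_s$. Since $\sum|G_k|^3\le2\eta^{-2}$ and $\sum|G_k|^4\le2\eta^{-3}$, the other terms integrate to $O_\prec(1/\eta_s)$. By Gronwall's inequality, $g-i\prec1/\eta_s$, and w.o.p.\ we never stop.

\emph{Step 2: decay of the variance.} Let
\[
I=\Im f[u],\qquad Q=\frac12\sum_{k,l}p_kp_l(u_k-u_l)^2=P\,\Im f[u^2]-I^2.
\]
The vector $u^2$ satisfies $\dot v=\mathcal Kv-r$ with $r_k=\sum_{l\ne k}(u_k-u_l)^2/(\lambda_k-\lambda_l)^2$. The It\^o corrections of the two products in $Q$ cancel, so
\[
dQ=\sum_kq_k\,\Im d\Xi_k-P\sum_kp_kr_k\,ds,\qquad q_k=\sum_lp_l(u_k-u_l)^2,\qquad\|q\|_p=2Q.
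\]
Now observe that
\[
\frac{p_k+p_l}{p_kp_l}=\frac{|\lambda_k-i\eta|^2+|\lambda_l-i\eta|^2}\eta\ge\frac{(\lambda_k-\lambda_l)^2}{2\eta}.
\]
This gives the Poincar\'e inequality $\sum_kp_kr_k\ge Q/(2\eta)$. If $u$ is constant, then $Q$ vanishes identically. Otherwise $Q>0$ at all times, and Step 1 and \eqref{size} give
\[
d\log Q\le\Big(-\frac1{2\eta}+O_\prec(\eta^{-2})\Big)ds+d\cN,
\]
where $\cN$ is a martingale of rate at most $8\eta^{-2}$. As $\int\eta^{-2}ds\le N^{-\kappa}$ and $Q_0\prec1$, we obtain $Q_s\prec(\eta_s/T)^{1/2}$.

\emph{Step 3: the mean.} Put $\Delta=2|I_0|+T^{-1/4}$, and stop when $|I|$ reaches $\Delta$. Until then, by Cauchy--Schwarz,
\begin{equation}\label{ubound}
\|u\|_p\le(Q+I^2)^{1/2}\prec\Delta\,\eta^{1/4}.
\end{equation}
By \eqref{size}, $I-I_0\prec N^{-\kappa/4}\Delta$. So w.o.p.\ we never stop, and \eqref{ubound} holds on $[0,T]$. Moreover, $I_0=\partial_\nu\sum_k\arctan(\alpha_k^\nu/\eta_0)$, and its derivatives in $\nu$ and $\eta_0$ are $O_\prec(1/T)$. Hence $I_0=\phi(\alpha')-\phi(\alpha)+O_\prec(N^\kappa/T)$.

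\emph{Step 4: conclusion.} Apply \eqref{obs} to $u$ at the lower height $y_*+T-s$. This increases each $|G_k|$ by at most a factor $CN^{2\kappa}$, and changes $g$ by $O_\prec(N^{3\kappa}/\eta_s)$. By \eqref{ubound}, the drift of $f[u]$ is $O_\prec(N^{C\kappa}\Delta\eta_s^{-7/4})$ and its rate is $O_\prec(N^{C\kappa}\Delta^2\eta_s^{-3/2})$. So its increment over $[0,T]$ is $O_\prec(N^{C\kappa}\Delta)$. The real part of this increment is $\partial_\nu\ell(\alpha^\nu)+O_\prec(1/T)$.
\end{proof}

Let $\alpha^{[\vartheta]}_k=\pi k+\vartheta$, and define
\[
\Psi(\vartheta)=\E\exp\big(\gamma\ell(\alpha^{[\vartheta]})\big).
\]
By \eqref{lattice}, $\phi(\alpha^{[\vartheta]})=\vartheta+O_\prec(1/T)$. Part (ii) of the proposition now follows from Lemmas \ref{moments} and \ref{relax}.

\begin{proof}[Proof of Proposition \ref{local}(i)]
We may assume that $A$ is diagonal, with entries $a_1<\dots<a_N$. By regularity and the Helffer--Sj\"ostrand formula \cite{EY}, an interval $I$ within distance $\frac12N^{-1+\sqrt\epsilon}$ of $x$ contains $N\varrho_x|I|/\pi+O_\prec(1)$ of these entries. So if $|a_{k_0}-\Re\tilde z|\prec1/N$, then
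\[
\alpha_k=N\varrho_x(a_{k_0+k}-\Re\tilde z),\qquad|k|\le J,
\]
is a configuration. Call these indices \emph{near} and the others \emph{far}. With $\varphi_k=|a_k-\tilde z|^{-1}$, we have $\sum_k\varphi_k\prec N$, and hence $\sum_{\rm far}\varphi_k^2\prec N^2/J$. We claim that
\begin{equation}\label{far}
\frac1N\sum_{\rm far}\frac1{a_k-z}=\Re\fm+O_\prec(J^{-1/2})\qquad\text{for }|z-\Re\tilde z|\le\sqrt J/N.
\end{equation}
At $z=\Re\tilde z+i\sqrt J/N$, this follows by subtracting \eqref{lattice} from the regularity estimate. The bound on $\sum_{\rm far}\varphi_k^2$ extends it to the disc.

Integrating \eqref{far} from $\Re\tilde z$ to $\tilde z$ shows that $\phi(\alpha)\equiv\vartheta+O_\prec(TJ^{-1/2})$ modulo $\pi$. Also $\phi(\alpha)\prec1$, and increasing $k_0$ by one increases $\phi(\alpha)$ by $\pi+O(T/J)$. So we may choose $k_0$ such that $\phi(\alpha)=\vartheta+O(1/T)$. By Lemmas \ref{moments} and \ref{relax}, $\E e^{\gamma\ell(\alpha)}\sim\Psi(\vartheta)$.

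It remains to decouple the far indices. For $s\in[0,1]$, let $X_s$ be obtained from $\sqrt tV$ by multiplying every entry that has a far index by $\sqrt s$. Put $z_s=x+(1-s)t\Re\fm+i\eta_*$, and
\[
\ell_s=\log|\det(A+X_s-z_s)|-\log|\det(A-\tilde z)|+\tfrac12T-\tfrac12sNt(\Re\fm)^2.
\]
Then $\ell_1=\ell$, and $\ell_0$ has the law of $\ell(\alpha)$ up to a deterministic shift $O_\prec(T^2/J)$. Let $R=(A+X_s-z_s)^{-1}$, and
\[
F=\frac1N\sum_{\rm far}R_{kk},\qquad F'=\frac tN\sum_{k\ \rm far}\sum_l|R_{kl}|^2.
\]
Gaussian interpolation gives the identity of Lemma \ref{interp} for $\gamma\ell_s$, with $b_s=O(F')$ and
\[
a_s=\gamma Nt\,\Re\Big[(\Re\fm-F)\av R+\tfrac12\big(F^2-(\Re\fm)^2\big)\Big]+O(F').
\]
By Lemma \ref{rough} and \eqref{far}, we have $\av R\prec N^{C\epsilon}$, $F-\Re\fm\prec N^{C\epsilon}J^{-1/2}$ and $F'\prec N^{C\epsilon}/J$. Since $J\ge N^{\sqrt\epsilon/2}$, Lemma \ref{interp} applies for small $\epsilon$ and completes the proof.
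\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(iii)]
The function $\Psi$ depends only on $\beta,\gamma,T,y_*$ and $J$. The proofs of (i), (ii) and Lemma \ref{dereg} used only the orders of magnitude of $t$, $\eta_*$ and $J$. We may therefore compute $\bar\Psi$ with $N$ odd, $x=0$, $\fm=i$, $t=T/N$ and $\eta_*=y_*/N$.

Let $(V_s)_{s\in[0,1]}$ be the matrix Brownian motion from $0$ to $V$, and let $R=(V_s-i(1-s))^{-1}$ for $s\le1-t$. It\^o's formula gives
\[
d\Tr\log(V_s-i(1-s))=d\cM-\Big(\frac N2+\frac N2(\av R-i)^2+\frac{2-\beta}{2\beta}\av{R^2}\Big)ds,
\]
where $d[\cM,\cM]=\frac2\beta\av{R^2}ds$ and $d[\cM,\overline\cM]=\frac2\beta\av{RR^*}ds$. By eigenvalue rigidity for the GOE and GUE \cite{EY},
\[
\av R-i\prec\frac1{N(1-s)},\qquad\av{R^2}+\frac1{1+s}\prec\frac1{N(1-s)^2}.
\]
So for $A=V_{1-t}$, up to errors $O_\prec(1/T)$ and a deterministic imaginary constant,
\begin{gather*}
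\Tr\log(A-it)=-\tfrac12N(1-t)+\tfrac12\log(2/\beta)+\cM,\\
[\Re\cM]=\frac1\beta\log\frac1{2t},\qquad[\Im\cM]=\frac1\beta\log\frac2t,\qquad[\Re\cM,\Im\cM]=0.
\end{gather*}
The exponential martingale argument of Section \ref{mesosec} now computes the moment of $|\det(A-it)|^\gamma$ and shows that the phase is equidistributed under this weight. The matrix $A$ is w.o.p.\ regular at $0$. Thus (i), (ii), the argument for \eqref{factor} and Lemma \ref{dereg} give
\begin{equation}\label{goe1}
\E^*\big[e^{\gamma N/2}|\det V|^\gamma\big]\sim(2/\beta)^{\gamma/2}(2t)^{-\gamma^2/2\beta}\,\bar\Psi.
\end{equation}

On the other hand, for odd $N$ the variable $N^{N/2}|\det V|$ is distributed as a product of independent chi variables. This product is $\sqrt2\,\chi_1\chi_3^2\chi_5^2\cdots\chi_N^2$ if $\beta=1$ \cite{DLC,BL}, and $\chi_1\chi_3\chi_3'\cdots\chi_N\chi_N'$ if $\beta=2$ \cite{MN}. Therefore
\[
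\E|\det V|^\gamma=\Big(\frac2\beta\Big)^{\gamma/2}\Big(\frac2N\Big)^{\gamma N/2}\frac{\Gamma(\frac{1+\gamma}2)}{\sqrt\pi}\left(\frac{\mathsf G(3/2)\,\mathsf G(N/2+1+\gamma/\beta)}{\mathsf G(3/2+\gamma/\beta)\,\mathsf G(N/2+1)}\right)^\beta.
\]
As $z\to\infty$, we have $\mathsf G(z+1+a)/\mathsf G(z+1)=(1+o(1))(2\pi)^{a/2}z^{az+a^2/2}e^{-az}$. It follows that
\begin{equation}\label{goe2}
\E\big[e^{\gamma N/2}|\det V|^\gamma\big]\sim(2/\beta)^{\gamma/2}c_\beta(\gamma)(N/2)^{\gamma^2/2\beta}.
\end{equation}
This holds for every $\gamma>0$, so $\E^*$ may be replaced by $\E$ in \eqref{goe1}. Comparing \eqref{goe1} with \eqref{goe2} gives $\bar\Psi\sim c_\beta(\gamma)T^{\gamma^2/2\beta}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} B. Altshuler, B. Shklovskii, Repulsion of energy levels and conductivity of small metal samples, Sov. Phys. JETP 64 (1986).
\bibitem{AA} A. Andreev, B. Altshuler, Spectral statistics beyond random matrix theory, Phys. Rev. Lett. 75 (1995).
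\bibitem{Ber} N. Berestycki, An elementary approach to Gaussian multiplicative chaos, Electron. Commun. Probab. 22 (2017).
\bibitem{BWW} N. Berestycki, C. Webb, M. D. Wong, Random Hermitian matrices and Gaussian multiplicative chaos, Probab. Theory Relat. Fields 172 (2018).
\bibitem{BL} F. Bornemann, M. La Croix, The singular values of the GOE, Random Matrices Theory Appl. 4 (2015).
\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, J. Eur. Math. Soc. 24 (2022).
\bibitem{BEYY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BLZ} P. Bourgade, P. Lopatto, O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, Geom. Funct. Anal. 35 (2025).
\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel, A. Nikeghbali, Fisher--Hartwig asymptotics and critical moments for the circular beta ensemble, arXiv:2611.02205.
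\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, Eigenstate thermalization hypothesis for Wigner matrices, Comm. Math. Phys. 388 (2021).
\bibitem{CL} G. Cipolloni, B. Landon, Gaussian multiplicative chaos for i.i.d.\ matrices, arXiv:2605.29962.
\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert, C. Webb, How much can the eigenvalues of a random Hermitian matrix fluctuate?, Duke Math. J. 170 (2021).
\bibitem{DLC} R. Delannay, G. Le Ca\"er, Distribution of the determinant of a random real-symmetric matrix from the Gaussian orthogonal ensemble, Phys. Rev. E 62 (2000).
\bibitem{Des} P. Desrosiers, Duality in random matrix ensembles for all $\beta$, Nuclear Phys. B 817 (2009).
\bibitem{D2} S. Dubova, K. Yang, H.-T. Yau, J. Yin, Delocalization of two-dimensional random band matrices, arXiv:2503.07606.
\bibitem{D3} S. Dubova, F. Yang, H.-T. Yau, J. Yin, Delocalization of non-mean-field random matrices in dimensions $d\ge3$, arXiv:2507.20274.
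\bibitem{EK} L. Erd\H{o}s, A. Knowles, The Altshuler--Shklovskii formulas for random band matrices I, Comm. Math. Phys. 333 (2015); II, Ann. Henri Poincar\'e 16 (2015).
\bibitem{ER} L. Erd\H{o}s, V. Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.
\bibitem{EY} L. Erd\H{o}s, H.-T. Yau, \emph{A Dynamical Approach to Random Matrix Theory}, AMS, 2017.
\bibitem{FHK} Y. Fyodorov, G. Hiary, J. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, Phys. Rev. Lett. 108 (2012).
\bibitem{FKS} Y. Fyodorov, B. Khoruzhenko, N. Simm, Fractional Brownian motion with Hurst index $H=0$ and the Gaussian Unitary Ensemble, Ann. Probab. 44 (2016).
\bibitem{HL} J. Huang, B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, Probab. Theory Relat. Fields 175 (2019).
\bibitem{Kiv} P. Kivimae, Gaussian multiplicative chaos for Gaussian orthogonal and symplectic ensembles, Electron. J. Probab. 29 (2024).
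\bibitem{LN} G. Lambert, J. Najnudel, Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E, arXiv:2407.19817.
\bibitem{LOS} G. Lambert, D. Ostrovsky, N. Simm, Subcritical multiplicative chaos for regularized counting statistics from random matrix theory, Comm. Math. Phys. 360 (2018).
\bibitem{MN} M. L. Mehta, J.-M. Normand, Probability density of the determinant of a random Hermitian matrix, J. Phys. A 31 (1998).
\bibitem{NSW} M. Nikula, E. Saksman, C. Webb, Multiplicative chaos and the characteristic polynomial of the CUE: the $L^1$-phase, arXiv:1806.01831.
\bibitem{Nua} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.
\bibitem{RV} R. Rhodes, V. Vargas, Gaussian multiplicative chaos and applications: a review, Probab. Surv. 11 (2014).
\bibitem{SS} M. Shcherbina, T. Shcherbina, Characteristic polynomials for 1D random band matrices from the localization side, arXiv:1602.08737.
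\bibitem{Sh1} T. Shcherbina, On the second mixed moment of the characteristic polynomials of the 1D band matrices, arXiv:1209.3385.
\bibitem{Sh2} T. Shcherbina, Universality of the second mixed moment of the characteristic polynomials of the 1D band matrices: real symmetric case, arXiv:1410.3084.
\bibitem{SW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, Electron. Commun. Probab. 24 (2019).
\bibitem{Webb} C. Webb, The characteristic polynomial of a random unitary matrix and Gaussian multiplicative chaos: the $L^2$-phase, arXiv:1410.0939.
\bibitem{XYYY} C. Xu, F. Yang, H.-T. Yau, J. Yin, Bulk universality and quantum unique ergodicity for random band matrices in high dimensions, Ann. Probab. 52 (2024).
\bibitem{YY} H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
\end{thebibliography}
\end{document}
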